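\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mov}{\mathrm{Mov}}
\newcommand{\oMov}{\overline{\mathrm{Mov}}}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\PsAut}{\mathrm{PsAut}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
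\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Deformation invariance of the cone conjecture for Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the movable cone conjecture is a deformation invariant of $\QQ$-factorial terminal Calabi--Yau pairs, in every dimension and with no hypothesis on the cohomology of the structure sheaf or on the Picard number. It is likewise a deformation invariant of projective manifolds with vanishing first Chern class. Using the recent abundance theorems, we also show that the nef cone conjecture passes from the very general fiber of a family to every klt fiber.
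\end{abstract}
\maketitle

\section{Introduction}
The contractions of a projective variety $X$ are encoded in its nef cone $\Nef(X)$, and its small modifications in the closed movable cone $\oMov(X)$. Both cones are rational polyhedral when $X$ is a Fano manifold. This often fails for a \emph{Calabi--Yau pair}, that is, a complex projective klt pair $(X,\Delta)$ with $\Delta$ an effective $\QQ$-divisor and $K_X+\Delta\sim_\QQ0$. The conjectures of Morrison, Kawamata and Totaro \cite{Mor93,Kaw97,Tot10} say that the failure is accounted for by symmetries. Write $\Nef^+(X)$ and $\Mov^+(X)$ for the convex hulls of the rational points of the two cones, and $\PsAut(X,\Delta)$ for the group of birational self-maps which are isomorphisms in codimension one and preserve $\Delta$.

\begin{conjecture}[nef cone conjecture]
For a Calabi--Yau pair $(X,\Delta)$, the group $\Aut(X,\Delta)$ has a rational polyhedral fundamental domain on $\Nef^+(X)$.
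\end{conjecture}

\begin{conjecture}[movable cone conjecture]
For a Calabi--Yau pair $(X,\Delta)$, the group $\PsAut(X,\Delta)$ has a rational polyhedral fundamental domain on $\Mov^+(X)$.
\end{conjecture}

Replacing $\Mov^+(X)$ by $\Mov^e(X)=\oMov(X)\cap\Eff(X)$ gives the \emph{effective} movable cone conjecture, which implies the form above.

The conjectures are known for surfaces \cite{Ste85,Tot10}, abelian varieties \cite{PS12}, hyperk\"ahler manifolds \cite{Mar11,AV17} and most terminal symplectic varieties \cite{LMP24}; see \cite{Gac25} for finite quotients. Xu \cite{Xu26} has recently deduced the rationally connected case from the existence of good minimal models. The general case is open.

Lutz \cite{Lut24} proved that each of the two conjectures is invariant under deformation for smooth threefolds with trivial canonical bundle and $H^1(\cO)=H^2(\cO)=0$. His proof uses Wilson's classification of threefold contractions, the smoothness of threefold flops, and the constancy of the Picard number. In higher dimension, the cones of a terminal fiber and of the generic fiber are compared in \cite[Theorem 4.2]{FHS25} and \cite[Lemma 2.12]{Xu26}, again when $H^1(\cO)=H^2(\cO)=0$. The conjecture for the generic fiber is transferred to the total space in \cite{LZ22}, and its consequences after shrinking the base are studied in \cite{CLLZ25}.

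Our main result extends Lutz's theorem on the movable cone to every dimension and to singular pairs, and removes the cohomological hypothesis.

\begin{theorem}\label{thm:A}
Let $(\cX,\Delta)\to S$ be a family of Calabi--Yau pairs over a smooth connected variety. The movable cone conjecture holds for a given $\QQ$-factorial terminal fiber if and only if it holds for a very general fiber. In particular, if it holds for one $\QQ$-factorial terminal fiber, then it holds for all of them.
\end{theorem}

The Picard number may jump in such a family, so the cones being compared need not have the same dimension. For manifolds, the deformation may also pass through nonprojective fibers.

\begin{corollary}\label{cor:kahler}
Let $X$ and $X'$ be projective manifolds with vanishing real first Chern class which are fibers of a smooth family of compact K\"ahler manifolds over a connected complex manifold. The movable cone conjecture holds for $X$ if and only if it holds for $X'$.
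\end{corollary}

Our second theorem allows arbitrary klt fibers. It uses two abundance theorems from 2026, recalled in Theorem~\ref{thm:abundance}, which are so far available only as preprints. Theorem~\ref{thm:A} and Corollary~\ref{cor:kahler} do not depend on them.

\begin{theorem}\label{thm:B}
Let $(\cX,\Delta)\to S$ be a family of Calabi--Yau pairs over a smooth connected variety.
\begin{enumerate}
\item If the nef cone conjecture holds for a very general fiber, then it holds for every fiber.
\item Suppose that the effective movable cone conjecture holds for a terminal model of one fiber. Then it holds for a very general fiber and for every $\QQ$-factorial terminal fiber, and the nef cone conjecture holds for every fiber.
\end{enumerate}
\end{theorem}

Thus the nef and effective movable cone conjectures, taken together, are a deformation invariant of $\QQ$-factorial terminal Calabi--Yau pairs. Deformation invariance is false for log canonical pairs, even in log smooth families of surfaces (Example~\ref{ex:lc}).

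\subsection*{Outline of proof}
We first show that the cone conjecture depends only on the cone, its rational structure and its volume function (Proposition~\ref{prop:criterion}). This follows from finiteness theorems of Birkar \cite{Bir23} and Serebrennikov \cite{Ser26}. As a result we never have to deform an automorphism, and we need no information about deformation spaces of singular pairs.

We then locate the jumps of the Picard number, by showing that the Beauville--Bogomolov decomposition of the generic fiber extends across any klt fiber (Theorem~\ref{thm:splitting}). Over a curve, after a base change,
\[
\cX=(\cM\times\cP)/G
\]
with $G$ finite. The fibers of $\cM$ are products of abelian and symplectic varieties, and the fibers of $\cP$ satisfy $H^1(\cO)=H^2(\cO)=0$. The conjectures hold for all fibers of $\cM/G$, so we are reduced to $\cP/G$.

For this family we cover the movable cone of the generic fiber by copies of the movable cone of the special fiber (Theorem~\ref{thm:chambers}). For smooth threefolds these are the Weyl chambers of \cite{Lut24}. We do not construct a Weyl group. Instead we describe the chambers as the domains of linearity of a minimum of integral linear forms, which shows that a rational polyhedral cone meets only finitely many of them.

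Two natural statements are not proved here. We do not obtain the movable cone conjecture for a terminal model of an arbitrary klt fiber; this would give invariance under extremal transitions in both directions. Also, to pass from a special fiber to the very general one we use the movable cone conjecture. For smooth threefolds Lutz shows that the nef cone conjecture passes in this direction on its own, and we do not extend that implication.

\section{Preliminaries}
We work over $\CC$, follow \cite{KM98}, and often omit boundaries from the notation. A pair is \emph{terminal} if every exceptional divisor over it has positive discrepancy. A \emph{terminal model} of a Calabi--Yau pair is a $\QQ$-factorial terminal Calabi--Yau pair with a crepant birational morphism to it. It exists by \cite[Corollary 1.4.3]{BCHM}, and terminal models of crepant birational pairs are isomorphic in codimension one. A \emph{small modification} is a birational map to a normal projective variety which is an isomorphism in codimension one. It is an \emph{SQM} if the target is $\QQ$-factorial.

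For a Calabi--Yau pair $X$, let $V(X)$ be the space of Weil $\RR$-divisors modulo algebraic equivalence. It equals $N^1(X')$ for any SQM $X'$, so it contains $\oMov(X)$ and its interior $\Mov^\circ(X)$. The movable cone conjecture therefore makes sense without $\QQ$-factoriality. We have $N^1(X)\subset V(X)$, with equality if and only if $X$ is $\QQ$-factorial. A rational class lies in $\Mov^\circ(X)$ if and only if it is ample on some small modification. The lattice attached to the ample cone $\Amp(X)$ is that of Cartier classes, and the lattice attached to $\Mov^\circ(X)$ is that of Weil classes.

A \emph{family of Calabi--Yau pairs} over a regular base is a flat projective morphism $\cX\to S$ with an effective $\QQ$-divisor $\Delta$ containing no fiber, such that $K_\cX+\Delta$ is $\QQ$-Cartier and all geometric fibers are Calabi--Yau pairs.

\subsection{Minimal models}
Let $B$ be a point or the spectrum of the local ring of a smooth curve. Let $(Y,\Delta)$ be a $\QQ$-factorial klt pair, projective over $B$, with $K_Y+\Delta\sim_\QQ0$.

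\begin{theorem}[{\cite[Corollary 1.1.5]{BCHM}}]\label{thm:BCHM}
Inside the big cone, the nef cones of the SQMs of $Y$ over $B$ are locally rational polyhedral and form a locally finite decomposition of $\oMov(Y/B)$.
\end{theorem}

The next theorem is needed only for Theorem~\ref{thm:B}, and we indicate each use of it.

\begin{theorem}\label{thm:abundance}\hfill
\begin{enumerate}
\item \textup{(\cite{Ope26a}; \cite[Theorem 1.1]{HJL26})} A klt pair which is projective over a quasi-projective variety, and whose log canonical divisor is relatively pseudo-effective, has a relative good minimal model.
\item \textup{(\cite{Ope26b})} A nef $\QQ$-Cartier divisor on a Calabi--Yau pair is numerically equivalent to a semiample one.
\end{enumerate}
\end{theorem}

By the geography of log models \cite[Theorem 3.4]{SC11} (see also \cite{LZ22}), part (1) has the following consequence.

\begin{corollary}\label{cor:geography}
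Let $\Pi\subset N^1(Y/B)$ be a cone generated by finitely many effective rational classes. Then $\Pi\cap\oMov(Y/B)$ is a finite union of cones, each generated by finitely many rational classes which are semiample on one and the same SQM of $Y$.
\end{corollary}

\subsection{Convex cones}
Let $C$ be an open convex cone in a real vector space $V$ with a rational structure, and assume that $\bar C$ contains no line. Let $C^+$ be the convex hull of the rational points of $\bar C$, and let $\Gamma\subset\GL(V)$ preserve $C$ and a lattice of rational points. The pair $(C,\Gamma)$ is of \emph{polyhedral type} if there is a rational polyhedral cone $\Pi\subset\bar C$ with $\Gamma\cdot\Pi\supset C$. One may equally allow finitely many such cones, by passing to their convex hull. We write $\sigma^\circ$ for the relative interior of a cone $\sigma$.

\begin{theorem}[{\cite[3.8, 4.1, 4.14, 4.15]{Loo14}}]\label{thm:Looijenga}\hfill
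\begin{enumerate}
\item For rational polyhedral cones $\Pi_1,\Pi_2\subset\bar C$, the set $\{\gamma\Pi_1\cap\Pi_2\mid\gamma\in\Gamma\}$ is finite.
\item If $(C,\Gamma)$ is of polyhedral type and $\Pi$ is as above, then $\Gamma\cdot\Pi=C^+$, the group $\Gamma$ is finitely generated, and it has a rational polyhedral fundamental domain on $C^+$.
\end{enumerate}
\end{theorem}

So the two conjectures say that $\Amp(X)$ and $\Mov^\circ(X)$ are of polyhedral type for the images of $\Aut(X,\Delta)$ and $\PsAut(X,\Delta)$.

\begin{remark}\label{rem:effective}
Corollary~\ref{cor:geography} gives $\Mov^e(X)\subset\Mov^+(X)$. Hence, given Theorem~\ref{thm:abundance}, the effective movable cone conjecture holds if and only if the movable cone conjecture holds and all classes in $\Mov^+(X)$ are effective.
\end{remark}

We need two formal lemmas. For descent statements related to the first, see \cite{Gac25}.

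\begin{lemma}\label{lem:invariants}
Let $(C,\Gamma)$ be of polyhedral type, and let $G\subset\Gamma$ be a finite subgroup with centralizer $Z$. Then $(C\cap V^G,Z)$ is of polyhedral type.
\end{lemma}
\begin{proof}
Choose $\Pi$ with $\Gamma\cdot\Pi\supset C$, and let $\Sigma$ be the set of $\gamma$ such that $\gamma\Pi\cap\Pi$ meets $C$. By Theorem~\ref{thm:Looijenga}(1), there is a finite set of rational points of $C$ meeting each of these intersections. If $y$ is one of them and $y\in\gamma\Pi$, the same result applied to the ray through $y$ leaves finitely many possibilities for $\gamma^{-1}y$. Stabilizers of points of $C$ are finite, so $\Sigma$ is finite.

Let $x\in C\cap V^G$ and choose $\gamma$ with $\gamma x\in\Pi$. Then $g\mapsto\gamma g\gamma^{-1}$ maps $G$ into $\Sigma$. There are finitely many such maps, so $\gamma$ lies in one of finitely many cosets $\gamma_iZ$. Hence $x\in Z\cdot(\gamma_i^{-1}\Pi\cap V^G)$.
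\end{proof}

\begin{lemma}\label{lem:cells}
Let $\cA$ be a $\Gamma$-invariant set of pairwise disjoint, relatively open convex subcones of $\bar C$. Let $\sigma_1,\dots,\sigma_m$ be rational polyhedral cones such that
\begin{itemize}
\item every $A\in\cA$ is contained in $\bigcup_i\Gamma\cdot\sigma_i^\circ$;
\item if $\sigma_i^\circ$ meets some $A\in\cA$, then it is contained in $A$.
\end{itemize}
Then $\cA/\Gamma$ is finite, and each $A\in\cA$ is of polyhedral type, in its linear span, for its stabilizer $\Gamma_A$.
\end{lemma}
\begin{proof}
Discard the $\sigma_i$ whose relative interior meets no member of $\cA$, and otherwise let $A_i\supset\sigma_i^\circ$ be the member it meets. If $x\in A\cap\gamma\sigma_i^\circ$, then $A=\gamma A_i$, so $\cA/\Gamma$ is finite. Fix $A$, and choose $\gamma_i$ with $\gamma_iA_i=A$ whenever possible. For $x$ and $\gamma$ as before we have $\gamma\gamma_i^{-1}\in\Gamma_A$. Thus $A$ is covered by the $\Gamma_A$-translates of the cones $\gamma_i\sigma_i\subset\bar A$.
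\end{proof}

\section{A numerical form of the cone conjecture}
In this section $(X,\Delta)$ is a Calabi--Yau pair, $C$ is either $\Amp(X)$ or $\Mov^\circ(X)$, and $\Lambda$ is the lattice attached to $C$. We write $\Gamma_X$ for the image in $\GL(\Lambda)$ of $\Aut(X,\Delta)$ or $\PsAut(X,\Delta)$, respectively.

\begin{theorem}[Birkar, Serebrennikov]\label{thm:finite}
For every $v>0$, the classes in $\Lambda\cap C$ of volume at most $v$ form finitely many $\Gamma_X$-orbits.
\end{theorem}
\begin{proof}
For $C=\Amp(X)$ this is \cite[Theorem A]{Ser26}, in the version for klt Calabi--Yau pairs proved there. Let $H\in\Mov^\circ(X)$ be a Weil divisor of volume at most $v$, and let $X_H$ be the small modification on which it is ample. Calabi--Yau pairs with fixed dimension and coefficients which carry a nef and big integral divisor of bounded volume are log bounded \cite[Corollary 1.6]{Bir23}. A log bounded family contains only finitely many isomorphism classes of small modifications of $(X,\Delta)$, by the version of \cite[Theorem B]{Ser26} for pairs (see also \cite[Theorem 2.8]{Xu26}).

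So, up to $\PsAut(X,\Delta)$, the divisor $H$ is ample on one of finitely many small modifications $X_i$. A fixed multiple of every class in $\Lambda\cap N^1(X_i)$ is a Cartier class, and we conclude by the ample case applied to the $X_i$.
\end{proof}

\begin{definition}
A subcone of $\bar C$ is \emph{$v$-bounded} if it is generated by classes $L_1,\dots,L_k\in\Lambda\cap\bar C$ whose sum lies in $C$ and has volume at most $v$.
\end{definition}

\begin{proposition}\label{prop:criterion}
The following are equivalent:
\begin{enumerate}
\item $(C,\Gamma_X)$ is of polyhedral type.
\item $(C,\Gamma)$ is of polyhedral type for some group $\Gamma$ which preserves the volume function on $C$.
\item For some $v$, the cone $C^+$ is covered by $v$-bounded cones.
\item For some $v$, the cone $C$ is covered by $v$-bounded cones.
\end{enumerate}
If the cones in \textup{(4)} can be generated by effective classes, then all classes in $C^+$ are effective.
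\end{proposition}
\begin{proof}
Clearly (1) implies (2), and (3) implies (4). Assume (2), and choose $\Pi$ with $\Gamma\cdot\Pi=C^+$. After scaling, the lattice preserved by $\Gamma$ is contained in $\Lambda$. Choose generators of $\Pi$ in this lattice. Their sum lies in $C$, since $\Pi$ meets $C$. If $v$ is its volume, then all translates of $\Pi$ are $v$-bounded. This gives (3).

Assume (4). Let $H_1,\dots,H_m$ represent the orbits in Theorem~\ref{thm:finite}. Let $F$ be the set of $L\in\Lambda\cap\bar C$ such that $H_j-L\in\bar C$ for some $j$. It is finite, because $\bar C\cap(H_j-\bar C)$ is compact. Every $v$-bounded cone has a $\Gamma_X$-translate generated by elements of $F$. Hence the translates of the cone $\Pi$ generated by $F$ cover $C$, which is (1). For the last assertion, keep only the effective elements of $F$ and use $\Gamma_X\cdot\Pi=C^+$.
\end{proof}

In particular, neither conjecture depends on the choice of $\Delta$. A finite quotient of a Calabi--Yau pair is again one, with the boundary given by the Hurwitz formula.

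\begin{proposition}\label{prop:product}
Let a finite group $G$ act on Calabi--Yau pairs $M$ and $P$, where $H^1(P,\cO_P)=0$. Set $X=(M\times P)/G$, $\bar M=M/G$ and $\bar P=P/G$. Pullback by the finite morphism $X\to\bar M\times\bar P$ gives identifications
\[
\Amp(X)=\Amp(\bar M)\times\Amp(\bar P),\qquad\Mov^\circ(X)=\Mov^\circ(\bar M)\times\Mov^\circ(\bar P).
\]
Each of the two cone conjectures holds for $X$ if and only if it holds for $\bar M$ and $\bar P$. If it holds for $M$, then it holds for $\bar M$.
\end{proposition}
\begin{proof}
For a finite quotient $Y\to Y/G$, pullback identifies $N^1(Y/G)$ with $N^1(Y)^G$ and $V(Y/G)$ with $V(Y)^G$, and multiplies volumes by the degree. It identifies $\Amp$ and $\Mov^\circ$ with the invariant parts of the corresponding cones of $Y$, because small modifications of $Y/G$ correspond to $G$-equivariant small modifications of $Y$. The last assertion now follows from Lemma~\ref{lem:invariants} and Proposition~\ref{prop:criterion}(2).

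Since $P$ has rational singularities and $H^1(P,\cO_P)=0$, the Picard group and the class group of $M\times P$ are the direct sums of those of the factors. By the K\"unneth formula, its ample and movable cones are products. Taking invariants gives the stated identifications, and on these cones $\vol(x,y)=c\vol(x)\vol(y)$ for a constant $c>0$.

Condition (4) of Proposition~\ref{prop:criterion} is unchanged if $\Lambda$ is replaced by a commensurable lattice. It passes from the factors to $X$ by taking products of cones. It passes from $X$ to each factor by projection, because the volumes of lattice points in the other factor are bounded away from zero, by Theorem~\ref{thm:finite}.
\end{proof}

In the same way, a class $(x,y)\in V(X)$ is effective if and only if $x$ and $y$ are.

\section{Abelian and symplectic factors}
A \emph{primitive symplectic variety} is a normal projective variety $Z$ with rational singularities and $H^1(Z,\cO_Z)=0$, whose reflexive $2$-forms are the multiples of one form $\omega$ that is nondegenerate on $Z_{\mathrm{reg}}$. It has canonical singularities and $K_Z\sim0$, and its terminal models and small modifications are again primitive symplectic. We say that $M$ is of \emph{abelian-symplectic type} if it is the product of an abelian variety, possibly a point, and finitely many primitive symplectic varieties.

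Let $\dim Z=2m$ and normalize $\int(\omega\bar\omega)^m=1$. There is a real quadratic form $q$ on $H^2(Z,\RR)$, proportional to a rational one, with $x^{2m}=q(x)^m$ \cite[Section 5]{BL22}. On $N^1(Z)$ it has signature $(1,\rho(Z)-1)$ and is given by $c_m\int x^2(\omega\bar\omega)^{m-1}$, where $c_m>0$ depends only on $m$. By the projection formula, $q$ is compatible with crepant pullback, and exceptional divisors are orthogonal to pulled back classes. The same computation on a common resolution shows that SQMs preserve $q$. Hence $\vol=q^m$ on $\oMov(Z)$.

The following theorem is due in most cases to \cite{PS12,LMP24,Gac25}. We need it without restrictions on $b_2$ or on the singularities.

\begin{theorem}\label{thm:symplectic}
Let a finite group $G$ act on a variety $M$ of abelian-symplectic type. The nef and movable cone conjectures hold for $M/G$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:product} and \cite{PS12}, it suffices to treat a primitive symplectic variety $Z$.

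Suppose first that $Z$ is $\QQ$-factorial and terminal. If $b_2(Z)\geq5$, both conjectures are proved in \cite{LMP24}. Otherwise $\rho(Z)\leq2$. Let $C$ be the cone in question. We may assume that $\rho(Z)=2$ and that $C$ has an irrational boundary ray. This ray is not big, by Theorem~\ref{thm:BCHM}, so it is isotropic. By Pell's equation, it is the attracting eigenray of an integral isometry $g$ of $q$. For a lattice point $H\in C$, the classes $g^kH$ with $k\geq0$ are distinct, lie in $C$, and have the same volume. By Theorem~\ref{thm:finite}, $\Gamma_Z$ is infinite. It therefore contains an element $\gamma$ which scales the two boundary rays of $C$ by $\lambda$ and $\lambda^{-1}$ with $\lambda>1$. The translates of the cone generated by $H$ and $\gamma H$ cover $C$.

In general, let $f\colon\tilde Z\to Z$ be a terminal model. Then $f^*\Nef(Z)$ is the face of $\Nef(\tilde Z)$ cut out by the contracted curves. For the movable cone we may assume that $Z$ is $\QQ$-factorial. The exceptional divisors $E_i$ of $f$ span the orthogonal complement of $f^*N^1(Z)$, and we claim that
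\begin{equation}\label{eq:face}
f^*\oMov(Z)=\oMov(\tilde Z)\cap\bigcap_iE_i^\perp.
\end{equation}
The inclusion $\supset$ holds because $f_*$ preserves movable classes. Conversely, let $D$ be ample on a small modification $Z'$, and let $f'\colon\tilde Z'\to Z'$ be a terminal model. Then $\tilde Z'$ is an SQM of $\tilde Z$, and $f'$ has the same exceptional divisors as $f$. The class $f'^*D$ is orthogonal to the $E_i$ and pushes forward to $D$, so it equals $f^*D$. Thus $f^*D$ is movable, which proves \eqref{eq:face}.

If $x$ is ample on an SQM of $\tilde Z$, then $q(x,E_i)q(x)^{m-1}=x^{2m-1}\cdot E_i>0$ there. So \eqref{eq:face} is a face of $\oMov(\tilde Z)$. In both cases, let $\Pi$ be a fundamental domain for $\tilde Z$. Apply Lemma~\ref{lem:cells} to the translates of the relative interior of our face, taking for the $\sigma_i$ the faces of $\Pi$. The result follows from Proposition~\ref{prop:criterion}(2).
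\end{proof}

The next lemma is used only for the effective conjecture. Its proof uses Hacon's stabilization of multiplier ideals \cite{Hac04}; see \cite{Kim24} for a related application to flips of bounded index.

\begin{lemma}\label{lem:nefmodel}
Let $Z$ be a $\QQ$-factorial terminal primitive symplectic variety of dimension $n$. Every Cartier divisor $L\in\oMov(Z)$ is nef on some SQM of $Z$.
\end{lemma}
\begin{proof}
Every SQM of $Z$ is a locally trivial deformation of $Z$ \cite[Theorem 6.16]{BL22}, so it has the same analytic singularities. The regional fundamental groups of these singularities are finite \cite{Bra21}, and only finitely many occur on $Z$. Considering index one covers, we find $r>0$ such that $rL$ is Cartier on every SQM. Set $p=4nr+1$.

Fix an ample divisor $A$ and a resolution $\mu\colon W\to Z$. For rational $t>0$, let $g_t(v)$ be the asymptotic order of vanishing of $L+tA$ along a divisorial valuation $v$, and let $\cJ_t=\cJ(W,p\|\mu^*(L+tA)\|)$. These ideals decrease as $t$ decreases. By Nadel vanishing and Castelnuovo--Mumford regularity, those with $t\leq1$ are globally generated after twisting by one fixed line bundle. So there is $t>0$ with $\cJ_s=\cJ_t$ for all $0<s<t$. The definition of multiplier ideals and subadditivity \cite{Laz04} give
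\[
p\,g_s(v)-a_W(v)<v(\cJ_s)=v(\cJ_t)\leq p\,g_t(v),
\]
where $a_W$ is the log discrepancy. As $Z$ is canonical, $g_s(v)-g_t(v)<a_Z(v)/p$.

Let $Z'$ be an SQM on which $L+tA$ is nef, hence semiample. On a common resolution, the pullback of $A$ from $Z'$ minus its pullback from $Z$ is an effective divisor $F$, by the negativity lemma. The asymptotic order of $L+sA$ along $v$, computed on $Z'$, is
\[
g_s(v)-g_t(v)-(t-s)v(F)<a_Z(v)/p=a_{Z'}(v)/p.
\]
By finite generation, there is thus an effective $D_s\sim_\QQ L+sA$ with $(Z',(p-1)D_s)$ klt.

Suppose that $L$ is negative on an extremal ray of $\overline{\mathrm{NE}}(Z')$. Choose $s<t$ so small that $L+2sA$ is also negative on it. By the cone theorem, the ray contains a curve $\ell$ with $-(p-1)D_s\cdot\ell\leq2n$. But $D_s\cdot\ell<\frac12L\cdot\ell\leq-\frac1{2r}$. Hence $p-1<4nr$, a contradiction.
\end{proof}

Combining the lemma with \eqref{eq:face} and Theorem~\ref{thm:abundance}(2), and then taking products and invariants, we obtain:

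\begin{corollary}\label{cor:effective}
Given Theorem~\ref{thm:abundance}, all classes in $\Mov^+(M/G)$ are effective, for $M$ and $G$ as in Theorem~\ref{thm:symplectic}.
\end{corollary}

\section{The Beauville--Bogomolov decomposition under degeneration}
\subsection{Degenerations}
Let $R$ be the local ring of a smooth complex curve at a closed point, with fraction field $K$. A \emph{degeneration} is a family $(\cX,\Delta)$ of Calabi--Yau pairs over $R$. We write $X_0$, $X_K$ and $X_\eta$ for the closed, generic and geometric generic fibers, and regard $X_\eta$ as a complex variety through an isomorphism $\bar K\cong\CC$. A \emph{base change} replaces $R$ by a local ring of a finite cover of the curve. It changes neither $X_0$ nor $X_\eta$.

By adjunction and its inversion, a normal projective pair over $R$ with connected geometric fibers and $\Delta\geq0$ is a degeneration exactly when $K_\cX+\Delta\sim_\QQ0$, $\lfloor\Delta\rfloor=0$ and $(\cX,\Delta+X_0)$ is plt. A \emph{model} of $\cX$ is a small modification $\cX'$ over $R$. It is again a degeneration, and $X_0'$ is crepant birational to $X_0$.

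Suppose that a finite group $G$ acts on a degeneration $\cP$ over $R$. An element which is trivial on $P_0$ also fixes a local equation of $P_0$, so it is trivial on $\cP$. Thus $\cP\to\cP/G$ is unramified at the generic point of $P_0$, and $\cP/G$ is a degeneration with closed fiber $P_0/G$.

The following uniqueness of klt limits is well known.

\begin{lemma}\label{lem:unique}
Let $(\cX,\Delta)$ be a degeneration. Let $\cY$ be normal, flat and projective over $R$, with $\Delta_\cY\geq0$, $(\cY,\Delta_\cY+Y_0)$ log canonical and $K_\cY+\Delta_\cY\sim_\QQ0$. If a birational map $X_K\dashrightarrow Y_K$ is an isomorphism in codimension one and respects the boundaries, then $\cX\dashrightarrow\cY$ is an isomorphism in codimension one.
\end{lemma}
\begin{proof}
On a common resolution, consider the crepant pullbacks of the boundaries $\Delta+X_0$ and $\Delta_\cY+Y_0$. They agree on the generic fiber by the negativity lemma. Their difference is therefore vertical and $\QQ$-linearly trivial, hence a multiple of the closed fiber. In both, the largest vertical coefficient is $1$, so they are equal. Every component of $Y_0$ is thus an lc place of $(\cX,\Delta+X_0)$, and the only such place is $X_0$.
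\end{proof}

\subsection{The decomposition}
We first put the decomposition theorem for pairs in Galois form.

\begin{proposition}\label{prop:galois}
Every Calabi--Yau pair $X$ has a quasi-\'etale Galois cover $M\times P$, where $M$ is of abelian-symplectic type, $H^1(P,\cO_P)=H^2(P,\cO_P)=0$, the boundary is pulled back from $P$, and the Galois group acts diagonally.
\end{proposition}
\begin{proof}
By Matsumura--Wang \cite{MW21}, who build on \cite{HP19}, there is a quasi-\'etale cover
\[
X'=A\times Z_1\times\dots\times Z_k\times P',\qquad P'=F\times Y_1\times\dots\times Y_l.
\]
Here $A$ is abelian, the $Z_j$ are irreducible symplectic with forms $\omega_j$, the $Y_i$ are irreducible Calabi--Yau of dimension at least three, $F$ is rationally connected, and the boundary is pulled back from $F$. Choose $X'$ with $\dim F$ minimal. Applying the theorem to a quasi-\'etale cover of $F$ then shows that this cover is rationally connected.

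A quasi-\'etale cover of a product is dominated by a product of quasi-\'etale covers. Hence no quasi-\'etale cover of $P'$ has nonzero reflexive $1$- or $2$-forms, and by \cite{GKKP} such covers satisfy $H^1(\cO)=H^2(\cO)=0$. We also note that a Calabi--Yau pair with $H^1(\cO)=0$ has no nonzero vector field tangent to the boundary: its connected automorphism group is linear, and is an abelian variety by \cite[Proposition 4.6]{Amb05}.

Let $X''$ be the Galois closure of $X'\to X$, with group $G''$. Over $X_{\mathrm{reg}}$, its tangent bundle splits as $T_M\oplus T_P$ with $T_M=T_A\oplus\bigoplus_jT_j$, according to the factors of $X'$. We claim that $G''$ preserves $T_A$ and $T_P$ and permutes the $T_j$.

The summand $T_P$ is the common kernel of all $1$- and $2$-forms, so it is preserved. For $g\in G''$, the bundle $g(T_M)$ is then the graph of a homomorphism $T_M\to T_P$ whose image is tangent to the boundary. Pull it back to a product cover and restrict it to a general copy of the last factor. There $T_M$ is trivial, so we obtain vector fields tangent to the boundary, and these vanish. Thus $T_M$ is preserved. Inside $T_M$, the summand $T_A$ is generated by the global sections, and $\bigoplus T_j$ is the common kernel of the $1$-forms. The $2$-forms restrict to $\bigoplus T_j$ as linear combinations of the $\omega_j$, and the $T_j$ are the minimal nonzero kernels of such combinations. This proves the claim.

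Now consider the fundamental groups of the regular loci, $\pi''\subset\pi'=\prod\pi_i\subset\pi$, where $i$ runs over the factors $A,Z_1,\dots,Z_k,P'$. The normal subgroup $\pi''\cap\pi_i$ of $\pi''$ is the image of the fundamental group of a general leaf of the corresponding foliation. By the claim, conjugation by $\pi$ permutes these subgroups. Their product is therefore normal and of finite index in $\pi$. The associated Galois cover is a product of covers of the factors, and we write it as $M\times P$. Its Galois group preserves $T_M$ and $T_P$, so it acts diagonally.
\end{proof}

\begin{theorem}\label{thm:splitting}
Let $\cX$ be a degeneration. After a base change, there are degenerations $\cM$ and $\cP$ with actions of a finite group $G$ such that $\cX=(\cM\times_R\cP)/G$, and for $b\in\{0,\eta\}$:
\begin{enumerate}
\item $M_b\times P_b\to X_b$ is crepant and quasi-\'etale;
\item $M_b$ is of abelian-symplectic type;
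\item $H^1(P_b,\cO)=H^2(P_b,\cO)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:galois} to $X_\eta$. After a base change, the cover, its factors and the action of its group $G$ are defined over $K$. Let $\tilde\cX$ be the normalization of $\cX$ in this cover. By Abhyankar's lemma, after a further base change $\tilde\cX\to\cX$ is unramified over the generic point of $X_0$. It is then quasi-\'etale, so the pulled back pair is plt and $\tilde\cX$ is a degeneration. By purity, the cover is \'etale over the regular locus of $\cX$, which contains that of $X_0$. Thus $\tilde X_0\to X_0$ is quasi-\'etale.

Let $\cH$ be an ample line bundle on $\tilde\cX$. The generic fiber is a product $\prod Y_i$ of an abelian variety, symplectic varieties and $P_K$. At most one factor has $H^1(\cO)\neq0$, so after a base change $\cH_K=\boxtimes H_i$ with $H_i$ ample. We now use the existence of limits of polarized Calabi--Yau pairs \cite[Theorem 2]{KX20}. After a base change, and replacing $\cH$ by a multiple, $Y_i$ extends to a flat projective $\cY_i$ over $R$ such that $(\cY_i,\Delta_i+Y_{i,0})$ is log canonical, $K_{\cY_i}+\Delta_i\sim_\QQ0$, and $H_i$ extends to an ample line bundle.

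A product of slc pairs is slc. By inversion of adjunction, the fiber product $\cY=\prod_R\cY_i$ satisfies the hypotheses of Lemma~\ref{lem:unique}. So $\tilde\cX\dashrightarrow\cY$ is an isomorphism in codimension one. It takes $\cH$ to an ample class, so it is an isomorphism. In particular, each $Y_{i,0}$ is klt and each $\cY_i$ is a degeneration. Grouping the factors gives $\tilde\cX=\cM\times_R\cP$. The action of $G$ is diagonal on the generic fiber, and by faithfully flat descent along the projections it induces regular actions on $\cM$ and $\cP$.

The numbers $h^j(\cO)$ are the same on both fibers of a degeneration \cite{KK10}, which gives (3). It remains to prove (2) for $b=0$. Each factor of $\cM$ has trivial canonical class, since this holds generically and its closed fiber is a principal prime divisor. So each factor of $M_0$ has canonical singularities and trivial canonical class. The limit of the abelian factor has $h^1(\cO)$ equal to its dimension. Its Albanese morphism is therefore birational \cite{Kaw81} and crepant, hence an isomorphism.

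Let $Z_0$ be the limit of a symplectic factor of dimension $2m$; for smooth generic fibers, compare \cite{KLSV}. We have $h^1(\cO_{Z_0})=0$ and $h^2(\cO_{Z_0})=1$. Since $Z_0$ has rational singularities, the Hodge structure $H^2(Z_0)$ is pure, and its $(2,0)$-part is spanned by a reflexive form $\omega\neq0$. The specialization map to the cohomology of a nearby very general fiber preserves top intersection numbers. Hence $x^{2m}=q(x)^m$ on $H^2(Z_0,\CC)$ for some quadratic form $q$.

For $h$ ample, consider $\varphi(s,s')=(h+s\omega+s'\bar\omega)^{2m}$. For reasons of type it is a polynomial in $ss'$, and its constant and linear terms are nonzero by the Hodge--Riemann relations. It is also the $m$-th power of a polynomial of degree at most two in $s,s'$. So $\varphi=(a+a'ss')^m$ with $a'\neq0$, and $(\omega\bar\omega)^m\neq0$. Thus $\omega^m$ is a nonzero section of the trivial canonical sheaf, and $\omega$ is nondegenerate on the regular locus.
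\end{proof}

Write $\bar\cP=\cP/G$. Its fibers satisfy $H^1(\cO)=H^2(\cO)=0$. Proposition~\ref{prop:product}, Theorem~\ref{thm:symplectic} and Corollary~\ref{cor:effective} give:

\begin{corollary}\label{cor:reduction}
For $b\in\{0,\eta\}$, the nef, respectively movable, cone conjecture holds for $X_b$ if and only if it holds for $\bar P_b$. Given Theorem~\ref{thm:abundance}, the same is true for the effective movable cone conjecture.
\end{corollary}

\section{The movable cone under degeneration}\label{sec:movable}
Throughout this section, $\cX$ is a degeneration of relative dimension $n>0$ whose fibers satisfy $H^1(\cO)=H^2(\cO)=0$. Since klt singularities are rational, the same vanishing holds for the fibers of every model.

The group $\Cl(X_\eta)$ is finitely generated and is unchanged by extensions of algebraically closed fields. The map $\Cl(X_K)\to\Cl(X_\eta)$ is injective, and $X_0$ is a principal prime divisor. After a base change we may therefore assume that
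\[
\Cl(\cX)=\Cl(X_K)=\Cl(X_\eta).
\]
Set $V=V(X_\eta)$ and $C=\Mov^\circ(X_\eta)$. For a $\QQ$-factorial model $\cX'$ we have $N^1(\cX'/R)=V$, and the relative movable, big and effective cones are those of $X_\eta$. By Theorem~\ref{thm:BCHM},
\begin{equation}\label{eq:cover}
C\subset\bigcup_{\cX'}\Nef^+(\cX'/R)\subset\bar C,
\end{equation}
where $\cX'$ runs over the $\QQ$-factorial models.

\begin{lemma}\label{lem:lift}
For every model $\cX'$, the restriction $\Pic(\cX')\to\Pic(X'_0)$ is surjective with torsion kernel. It identifies $\Amp(\cX'/R)$ with $\Amp(X'_0)$, and a nef class has the same volume on $X'_0$ and on $X_\eta$.
\end{lemma}
\begin{proof}
Since $H^2(X'_0,\cO)=0$, a line bundle on $X_0'$ lifts to all infinitesimal neighborhoods. By Grothendieck's existence theorem it lifts to $\cX'_{\hat R}$, where $\hat R$ is the completion. The group $\Cl(\cX'_{\hat R})$ injects into the class group of its geometric generic fiber, which is $\Cl(X_\eta)=\Cl(\cX')$. So the lift is the pullback of a divisorial sheaf on $\cX'$, and this sheaf is invertible by faithful flatness.

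A line bundle which is ample or nef on the closed fiber is so on the generic fiber. In particular, one that is numerically trivial on $X'_0$ is numerically trivial on $X'_\eta$, hence torsion. The statement on volumes is the constancy of intersection numbers.
\end{proof}

\begin{definition}
The degeneration $\cX$ is \emph{admissible} if $X_0$ is $\QQ$-factorial and $\cX=\cP/G$ for a finite group $G$ acting on a degeneration $\cP$ whose closed fiber is terminal.
\end{definition}

Admissibility is preserved by base change. For a $\QQ$-factorial model $\cX'$, let $r'\colon V\to V(X_0')$ be the restriction map. The next theorem replaces the Weyl chamber decomposition of \cite{Lut24}. For terminal $X_0$, the inclusion and the equality of volumes in (2) are close to \cite[Theorem 4.2]{FHS25} and \cite[Lemma 2.12]{Xu26}.

\begin{theorem}\label{thm:chambers}
Let $\cX$ be admissible. For every $\QQ$-factorial model $\cX'$, the fiber $X_0'$ is an SQM of $X_0$, and $r'\colon V\to V(X_0)$ is an isomorphism. Call $D'=r'^{-1}\Mov^\circ(X_0)$ the \emph{chamber} of $\cX'$. Then:
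\begin{enumerate}
\item $r'^{-1}$ takes Cartier classes on $X_0$ to Weil classes on $X_\eta$.
\item $D'\subset C$, the map $r'$ preserves volumes on $D'$, and the cones $D'^+$ cover $C$.
\item Fix a very ample divisor $H$ on $X_0$ and set $\lambda'(x)=r'(x)\cdot H^{n-1}$. Each form $\lambda'$ is integral and nonnegative on $\bar C$. If $\Xi$ is the set of all these forms, then
\[
D'=\{x\in C\mid\lambda'(x)<\lambda(x)\text{ for all }\lambda\in\Xi\setminus\{\lambda'\}\}.
\]
\end{enumerate}
In particular, two chambers are either equal or disjoint.
\end{theorem}
\begin{proof}
The normalization $\cP'$ of $\cX'$ in the function field of $\cP$ is a model of $\cP$. Every prime divisor on $P'_0$ has discrepancy at most zero over the terminal pair $P_0$, so it is a divisor on $P_0$. Passing to quotients, the map $X_0\dashrightarrow X'_0$ extracts no divisor. With Lemma~\ref{lem:lift} we obtain
\[
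\rk\Cl(X'_0)\leq\rk\Cl(X_0)=\rk\Pic(X_0)=\rk\Pic(\cX)\leq\dim V=\rk\Pic(X'_0)\leq\rk\Cl(X'_0).
\]
Equality holds throughout. So no divisor is contracted, $X'_0$ and $\cX$ are $\QQ$-factorial, and $r'$ is an isomorphism.

We claim that \emph{every SQM of $X_0$ is the closed fiber of a $\QQ$-factorial model with restriction map $r'$}. By Theorem~\ref{thm:BCHM}, a general segment between ample classes on two SQMs crosses finitely many facets of nef cones, all inside $\Mov^\circ(X_0)$. So it suffices to treat the SQM on the other side of such a facet of $\Nef(X_0')$.

Choose a rational class in the relative interior of the facet. Its lift to $\cX'$ is nef and big, and defines a contraction $f\colon\cX'\to\cZ$ of relative Picard number one. By Kawamata--Viehweg vanishing, $X_0'\to Z_0$ is the contraction defined by the original class. This class lies in $\Mov^\circ(X_0)$, so $X'_0\to Z_0$ is small. Then $f$ is small too, since an exceptional divisor would meet $X'_0$ in a contracted divisor.

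Let $f^+\colon\cX^+\to\cZ$ be the flop. By the first paragraph, $X_0^+$ is an SQM of $X_0$, so $X_0^+\to Z_0$ is small. Hence $f$ and $f^+$ are both isomorphisms over a neighborhood of each codimension one point of $Z_0$, and $\cX^+$ has restriction map $r'$. By Lemma~\ref{lem:lift}, $\Nef(X_0^+)$ is the cone on the other side of the facet. This proves the claim.

Applying the claim to $X_0$ itself, Lemma~\ref{lem:lift} gives (1). The claim also shows that $D'$ is covered by nef cones of models with restriction map $r'$. Since $D'$ is open, (2) follows from \eqref{eq:cover} and Lemma~\ref{lem:lift}.

The scheme $\cX'$ is regular at the codimension one points of $X'_0$. So horizontal Weil divisors restrict to Weil divisors, and effective ones to effective ones. Thus $\lambda'$ is integral and nonnegative on $\bar C$. Let $\cX''$ be another $\QQ$-factorial model. Then
\begin{equation}\label{eq:negativity}
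r''(x)-r'(x)\ \text{ is effective for all }x\in\Nef(\cX'/R).
\end{equation}
Indeed, on a common resolution the pullback of $x$ from $\cX''$ minus its pullback from $\cX'$ is effective and exceptional, by the negativity lemma. It does not contain the strict transform of $X_0$. Restricting to this strict transform and pushing forward to $X_0$ gives \eqref{eq:negativity}.

By the claim and \eqref{eq:negativity}, $\lambda'\leq\lambda$ on $D'$ for all $\lambda\in\Xi$. As $D'$ is open, the inequality is strict unless $\lambda=\lambda'$. Conversely, suppose that $\lambda'$ is the unique minimizer at $x\in C$. The set $\Xi$ consists of lattice points of the dual cone, so near $x$ only finitely many of its elements take values below a given bound. Hence $\lambda'$ is a minimizer at every $y$ close to $x$. Choose $\cX''$ on which $y$ is nef. Then $r'(y)-r''(y)$ is effective and has degree $\lambda'(y)-\lambda''(y)\leq0$, so it is zero. Thus $r'(y)\in\oMov(X_0)$ for all $y$ close to $x$, and $x\in D'$.
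\end{proof}

\section{The cone conjecture in families}
\subsection{Terminal fibers}
\begin{theorem}\label{thm:local}
Let $\cX$ be an admissible degeneration as in Section~\ref{sec:movable}. The movable cone conjecture holds for $X_0$ if and only if it holds for $X_\eta$.
\end{theorem}
\begin{proof}
Suppose that it holds for $X_0$. By Proposition~\ref{prop:criterion}, $\Mov^+(X_0)$ is covered by $v$-bounded cones. A fixed multiple of every Weil divisor on $X_0$ is Cartier, so after increasing $v$ we may take their generators to be Cartier. By Theorem~\ref{thm:chambers}(1) and (2), the images of these cones under all the maps $r'^{-1}$ are $v$-bounded and cover $C$. By Proposition~\ref{prop:criterion}, the conjecture holds for $X_\eta$.

Suppose conversely that it holds for $X_\eta$. Let $\Gamma\subset\GL(V)$ be the image of $\PsAut(X_\eta,\Delta_\eta)$, and let $\Pi$ be a fundamental domain, generated by lattice points $L_1,\dots,L_k$. Since $\Gamma$ is finitely generated, after a base change it is induced by maps defined over $K$. By Lemma~\ref{lem:unique} these are pseudo-automorphisms of $\cX$. So $\Gamma$ permutes the chambers.

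The vectors $(\lambda(L_1),\dots,\lambda(L_k))$ with $\lambda\in\Xi$ lie in $\ZZ_{\geq0}^k$. By Dickson's lemma, finitely many of them are minimal for the componentwise order, and each dominates a minimal one. Hence on $\Pi$ the function $\mu=\inf_{\lambda\in\Xi}\lambda$ is the minimum of finitely many rational linear forms. Subdivide $\Pi$ into a finite rational fan such that $\mu$ is linear on each of its cones $\sigma$.

For $\lambda\in\Xi$, the function $\lambda-\mu$ is linear and nonnegative on $\sigma$, so it vanishes either everywhere or nowhere on $\sigma^\circ$. Also, $\sigma^\circ$ is contained in $C$ or disjoint from it. By Theorem~\ref{thm:chambers}(3), $\sigma^\circ$ is contained in any chamber that it meets. Lemma~\ref{lem:cells} now shows that a chamber $D'$ is of polyhedral type for its stabilizer. Through $r'$, this stabilizer acts on $\Mov^\circ(X_0)$, and it preserves volumes by Theorem~\ref{thm:chambers}(2). We conclude by Proposition~\ref{prop:criterion}.
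\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The very general fibers of a family are isomorphic to its geometric generic fiber over an isomorphism of ground fields \cite[Lemma 2.1]{Via13}, and all our conjectures are invariant under such isomorphisms. Given $s\in S$, choose a smooth connected curve mapping to $S$ whose image contains $s$ and a very general point. Localizing at a point over $s$, we obtain a degeneration with $X_0=X_s$ and with $X_\eta$ isomorphic in this sense to a very general fiber.

Suppose that $X_0$ is $\QQ$-factorial and terminal, and apply Theorem~\ref{thm:splitting}. The quasi-\'etale cover $M_0\times P_0$ is terminal, so $P_0$ is terminal. By Proposition~\ref{prop:product}, the equality $N^1(X_0)=V(X_0)$ implies that $\bar P_0$ is $\QQ$-factorial. If $P_0$ is a point, the conjecture holds for both $X_0$ and $X_\eta$ by Theorem~\ref{thm:symplectic}. Otherwise $\bar\cP$ is admissible, and we conclude by Theorem~\ref{thm:local} and Corollary~\ref{cor:reduction}.
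\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kahler}]
By \cite{Bea83}, each fiber has the form $X_s=(M_s\times P_s)/G$. Here $M_s$ is a product of a torus and hyperk\"ahler manifolds, $P_s$ is a product of simply connected irreducible Calabi--Yau manifolds of dimension at least three, and $G$ acts freely and diagonally. The projective variety $\bar P_s=P_s/G$ does not depend on the chosen cover: it is the quotient by $\pi_1(X_s)$ of the corresponding factor of the universal cover. If $X_s$ is projective, the conjecture for $X_s$ is equivalent to the conjecture for $\bar P_s$, by Proposition~\ref{prop:product} and Theorem~\ref{thm:symplectic}. So it suffices to show that its validity for $\bar P_s$ is locally constant in $s$.

The cover extends over a small neighborhood $U$ of $s$. Since $H^1(P_s,\cO)=H^0(P_s,T_{P_s})=0$, the K\"unneth formula and unobstructedness give $\Def(M_s\times P_s)=\Def(M_s)\times\Def(P_s)$. After shrinking $U$, the cover is therefore a product $\cM\times_U\cP$, which gives the decomposition of each nearby fiber, and $G$ acts on $\cP$.

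As $H^2(P_s,\cO)=0$, we may assume that $\cP$ carries a $G$-linearized relatively very ample line bundle. So $\cP$ is pulled back from the $G$-fixed locus of a Hilbert scheme. Any two of its fibers are thus joined by a chain of smooth projective $G$-families over smooth connected curves. The quotient of such a family is admissible at every point of the curve, and Theorem~\ref{thm:local} applies.
\end{proof}

\subsection{Arbitrary klt fibers}
From here on we use Theorem~\ref{thm:abundance}. Let $Y/B$ be as in Theorem~\ref{thm:BCHM}. By a \emph{contraction} $X'$ of $Y$ we mean an SQM followed by a birational morphism onto a normal $X'$, projective over $B$. Let $A(X')\subset N^1(Y/B)$ be the pullback of $\Amp(X'/B)$. Since $X'$ is the ample model of each class in $A(X')$, any two such cones are equal or disjoint. The following lemma is a variant of arguments in \cite{LZ22,GLSW,Xu24}.

\begin{lemma}\label{lem:contractions}
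Let $\Gamma$ be a group of pseudo-automorphisms of $(Y,\Delta)$ over $B$, and let $\Pi\subset\oMov(Y/B)$ be generated by finitely many effective rational classes. The cones $A(X')$ contained in $\Gamma\cdot\Pi$ form finitely many orbits, and each is of polyhedral type for its stabilizer.
\end{lemma}
\begin{proof}
Let $\sigma$ be one of the cones given by Corollary~\ref{cor:geography}, or a face of one. Its generators are semiample on one SQM, so all classes in $\sigma^\circ$ are pullbacks of ample classes under one morphism from that SQM. If $\sigma^\circ$ meets $A(X')$, the target of this morphism is $X'$, and $\sigma^\circ\subset A(X')$. Now apply Lemma~\ref{lem:cells}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
As in the proof of Theorem~\ref{thm:A}, each fiber is the closed fiber of a degeneration $\cX$ with $X_\eta$ very general.

(1) By Corollary~\ref{cor:reduction}, we may assume that $\cX$ is as in Section~\ref{sec:movable}. Let $\Pi$ be a fundamental domain for $\Aut(X_\eta,\Delta_\eta)$ on $\Nef^+(X_\eta)$. Its generators are effective by Theorem~\ref{thm:abundance}(2). The image of the group in $\GL(N^1(X_\eta))$ is finitely generated, so after a base change $\Gamma=\Aut(X_K,\Delta_K)$ has the same image. By Lemma~\ref{lem:unique}, $\Gamma$ acts by pseudo-automorphisms on a small $\QQ$-factorialization of $\cX$. Since
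\[
\Amp(\cX/R)\subset\Amp(X_\eta)\subset\Gamma\cdot\Pi,
\]
Lemma~\ref{lem:contractions} shows that $\Amp(\cX/R)$ is of polyhedral type for its stabilizer. By Lemma~\ref{lem:lift} this cone is $\Amp(X_0)$, with the same volume function. By Proposition~\ref{prop:criterion}, the nef cone conjecture holds for $X_0$.

(2) Choose $\cX$ so that the effective movable cone conjecture holds for a terminal model $Y$ of $X_0$. Every Calabi--Yau pair $X'$ crepant birational to $X_0$ is a contraction of $Y$, and $A(X')\subset\Mov^e(Y)$. By Lemma~\ref{lem:contractions} and Proposition~\ref{prop:criterion}, these pairs form finitely many isomorphism classes and satisfy the nef cone conjecture. So there is one number $v$ such that each $\Nef^+(X')$ is covered by $v$-bounded cones.

Apply Theorem~\ref{thm:splitting}, and make a base change so that $\bar\cP$ is as in Section~\ref{sec:movable}. Let $\bar\cP'$ be a $\QQ$-factorial model of $\bar\cP$, and let $\cP'$ be its normalization in the function field of $\cP$. Then $\cX'=(\cM\times_R\cP')/G$ is a model of $\cX$. The morphism $X'_0\to\bar M_0\times\bar P'_0$ is finite, of a degree $d$ independent of the model.

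If $(x,y)$ is a Cartier class on $X'_0$, taking norms shows that $dx$ and $dy$ are Cartier classes. If it is also ample of volume at most $v$, then $\vol(dx)\geq1$, so $\vol(dy)\leq v'$ for a number $v'$ independent of the model. Projecting, we see that $\Nef^+(\bar P'_0)$ is covered by $v'$-bounded cones. By Lemma~\ref{lem:lift} and \eqref{eq:cover}, the lifts of all these cones are $v'$-bounded and cover $\Mov^\circ(\bar P_\eta)$. Their generators are nef on SQMs of $\bar P_\eta$, hence effective by Theorem~\ref{thm:abundance}(2). By Proposition~\ref{prop:criterion}, Remark~\ref{rem:effective} and Corollary~\ref{cor:reduction}, the effective movable cone conjecture holds for $X_\eta$, that is, for a very general fiber.

Lemma~\ref{lem:contractions}, applied to a small $\QQ$-factorialization, gives the nef cone conjecture for a very general fiber. By (1) it holds for every fiber.

Finally, choose $\cX$ so that $X_0$ is a given $\QQ$-factorial terminal fiber. Then $\bar\cP$ is admissible, and the effective movable cone conjecture holds for $\bar P_\eta$. By Theorem~\ref{thm:local}, the movable cone conjecture holds for $\bar P_0$. By Theorem~\ref{thm:chambers}(2), every class in $\Mov^+(\bar P_0)$ is the restriction of a class in $\Mov^+(\bar P_\eta)$, so it is effective. We conclude by Remark~\ref{rem:effective} and Corollary~\ref{cor:reduction}.
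\end{proof}

\section{Examples and applications}
Cantat and Oguiso \cite{CO15} proved the effective movable cone conjecture for a generic hypersurface of multidegree $(2,\dots,2)$ in $(\PP^1)^{n+1}$, $n\geq3$. Lutz \cite{Lut24} obtained the movable cone conjecture for all smooth ones when $n=3$. Theorem~\ref{thm:A}, Proposition~\ref{prop:product} and Theorem~\ref{thm:symplectic} give:

\begin{corollary}
Let $n\geq3$, and let $Y$ be a $\QQ$-factorial terminal fiber of a family of Calabi--Yau varieties, over a smooth connected base, which has a smooth hypersurface of multidegree $(2,\dots,2)$ in $(\PP^1)^{n+1}$ as a fiber. The movable cone conjecture holds for $Y$. It also holds for $(M\times Y)/G$, for any $M$ of abelian-symplectic type and any finite group $G$ acting on $M$ and $Y$.
\end{corollary}

The nef cone conjecture is known for general Schoen threefolds \cite{GM93} and for the smooth Schoen varieties of higher dimension in \cite{GLW24}. Theorem~\ref{thm:B}(1) extends it to their singular limits.

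\begin{corollary}
If the very general fiber of a family of Calabi--Yau varieties over a smooth connected base is a smooth Schoen variety, then the nef cone conjecture holds for every fiber.
\end{corollary}

We end with the standard example (see \cite{Tot10}) which shows that log canonical pairs cannot be allowed.

\begin{example}\label{ex:lc}
Blow up nine distinct points on a smooth plane cubic, and let $E$ be its strict transform. As the points vary, the log canonical pairs $(X,E)$ with $K_X+E\sim0$ form a log smooth family. If the points are the base points of a general pencil of cubics, the Mordell--Weil group preserves $E$ and has a rational polyhedral fundamental domain on $\Nef^+(X)=\Mov^+(X)$. If the points are very general, then $X$ has infinitely many $(-1)$-curves and no nontrivial automorphism, so there is no such domain.
\end{example}

\end{document}
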